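# One-bit quantization near the entropy bound, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** How accurately can a bandlimited function of $d$ variables, bounded by $\mu<1$, be approximated by a low-pass filtered array of signs on a grid oversampled by $\lambda$ in each direction? We show that the optimal error exponent is comparable to $H(\frac{1-\mu}{2})\lambda^d$, with absolute constants, where $H$ is the binary entropy. For $d\ge2$, previous schemes gave only an exponent of order $\lambda$. We also show that the entropy bound is attained with leading constant $1$ as $\mu\to1$, and as the number of quantizer levels grows. For $d=1$ and small amplitude we raise the best known rate from $0.102$ to $0.296$. The method is to prescribe the spectral density of the quantization error and factorize it through its cepstrum.

## 1. The problem and the results

Let $\mathcal A_M$ consist of $M\ge 2$ equally spaced points from $-1$ to $1$. For $0<\mu<1$, let $\mathcal B_\mu$ be the class of real functions on $\mathbb R^d$ that are bounded by $\mu$ and have spectrum in $Q=[-\frac12,\frac12]^d$. Fourier transforms use $e^{-2\pi i\xi\cdot t}$.

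A *kernel* is a real Schwartz function $\varphi$ such that $\hat\varphi$ is compactly supported and equals $1$ near $Q$. Put

$$E(\lambda)=\sup_{f\in\mathcal B_\mu}\ \inf_{q:\mathbb Z^d\to\mathcal A_M}\Big\|f-\lambda^{-d}\sum_n q_n\,\varphi(\cdot-n/\lambda)\Big\|_\infty,$$

$$r_d(M,\mu)=\sup_\varphi\ \liminf_{\lambda\to\infty}\frac{-\log_2E(\lambda)}{\lambda^d}.$$

This is the standard model of oversampled analog-to-digital conversion ($d=1$) and digital halftoning ($d=2$). Throughout,

$$p=\tfrac{1-\mu}2,\qquad D=(M-1)(1-\mu),\qquad H(p)=-p\log_2p-(1-p)\log_2(1-p).$$

### Previous results

For $d=1$ and $M=2$, Daubechies and DeVore [2] obtained superpolynomial accuracy. Güntürk [6] obtained exponential accuracy, with rate $0.076$.

The best rate known to me is due to Deift, Güntürk and Krahmer [3]. It is $\pi/(e^2\sigma\ln2)$, for integers $\sigma\ge1$ with $\cosh(\pi/\sqrt\sigma)<1+D$. For one bit this gives $0.102$ at small amplitude, and order $p$ as $p\to0$.

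In the other direction, counting gives $r_1\le\log_2M$, and Krahmer and Ward [11] proved $r_1(2,\mu)\le H(p)$; see also [1]. The gap between achievable rates and entropy bounds is raised in both [3] and [11]. Recent accounts of the area are [8, 9].

For $d\ge2$, the two-dimensional schemes of [9, 10] come with polynomial error bounds. Running a one-dimensional scheme on each row gives $e^{-c\lambda}$. I know of no previous proof that $r_d>0$ for any $d\ge2$.

### New results

The constants $c,C,p_0,D_0$ in these statements are positive and absolute.

**Theorem 1 (the order of the optimal exponent).** For all $d\ge1$ and $0<\mu<1$,
$$c\,H(p)\le r_d(2,\mu)\le H(p).$$

**Theorem 2 (the entropy bounds are asymptotically sharp).** Let $d\ge1$.

(a) If $p\le p_0$, then
$$r_d(2,\mu)\ge p\big(\log_2\tfrac1p-8\log_2\log_2\tfrac1p-C\big).$$
Hence $r_d(2,\mu)/H(p)\to1$ as $\mu\to1$.

(b) If $D\ge D_0$, then
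$$\log_2D-\tfrac12\log_2\log_2D-C\le r_d(M,\mu)\le\log_2M.$$
Hence $r_d(M,\mu)/\log_2M\to1$ as $M\to\infty$, for each fixed $\mu$.

**Theorem 3 (an explicit rate).** If $\sigma\ge1$ is an integer and $\cosh(\pi/\sqrt\sigma)<1+D$, then for every $d$,
$$r_d(M,\mu)\ge\frac{\pi^2}{8\sigma\ln2}.$$
In particular, $r_d(2,\mu)>0.296$ for $\mu\le0.058$.

Theorem 3 improves the rate of [3] by the factor $\pi e^2/8\approx2.9$. Proposition 8 shows that its constant is optimal for filters obeying the usual stability criterion. It also shows that such filters give only rate $O(p)$, so Theorem 2(a) needs a different kind of encoder.

I do not determine the exact value of $r_d$ at fixed $M$ and $\mu$. As in [11], encoders may be noncausal. Those of Section 5 are ordinary causal $\Sigma\Delta$ schemes.

### The method

Krampe, Kreiss and Paparoditis [12] generate a time series with a chosen spectral density. They compute its Wold filter from the Fourier coefficients of the log-density (the cepstrum), using Szegő's factorization and Pourahmadi's recursion [14]. They control the filter in $\ell^1$ through the smoothness of the density, and then drive it with artificial innovations.

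We do the same with a density that is exponentially small on the signal band, and our innovations are rounding errors. Control of the filter in $\ell^1$ is what keeps the quantizer stable.

Minimum-phase noise shaping is familiar in stochastic models of quantization noise [4, 5, 13]. All bounds here are deterministic and hold for every signal.

## 2. Reduction to sequences

We identify $h\in\ell^1(\mathbb Z)$ with $h(z)=\sum h_nz^n$. On the unit circle we write $z=e^{2\pi i\xi}$ with $|\xi|\le\frac12$, and $C^j$ norms refer to $\xi$. Parseval's identity and Cauchy–Schwarz give

$$\sum_n(1+|n|)^j|h_n|\le C_j\|h\|_{C^{j+1}}.\tag{1}$$

Call a real sequence $h$ *monic* if $h_0=1$ and $h_n=0$ for $n<0$.

A bounded array $e$ on $\mathbb Z^d$ is *$w$-high-pass* if $\kappa*e=0$ for every $\kappa\in\ell^1(\mathbb Z^d)$ whose Fourier series is smooth and supported in $(-\frac w2,\frac w2)^d$ modulo $1$. These arrays form a linear space that is closed under bounded pointwise limits. Let $N_w(e)$ be the $\ell^\infty$ distance from $e$ to this space.

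Call $\rho>0$ *attainable for $(d,M,\mu)$* if the following holds. For each $\rho'<\rho$ and all sufficiently small $w$, every $y:\mathbb Z^d\to[-\mu,\mu]$ admits $q:\mathbb Z^d\to\mathcal A_M$ with
$$N_w(y-q)<\exp(-\rho'/w^d).$$

**Lemma 4.** If $\rho$ is attainable for $(d,M,\mu)$, then $r_d(M,\mu)\ge\rho/\ln2$.

*Proof.* Let $a>1$, and choose a kernel with $\hat\varphi$ supported in $(-\frac a2,\frac a2)^d$. Put $w=a/\lambda$ and $y_n=f(n/\lambda)$.

By the sampling theorem, for large $\lambda$ the error at $t$ is $(\kappa*(y-q))_0$, where $\kappa_n=\lambda^{-d}\varphi(t+n/\lambda)$. By Poisson summation, the Fourier series of $\kappa$ is smooth and supported in $(-\frac w2,\frac w2)^d$. Also $\|\kappa\|_1\le C_\varphi$, uniformly in $t$ and $\lambda\ge1$. The error is therefore at most $C_\varphi N_w(y-q)$. Let $a\downarrow1$. ∎

The next lemma is the standard stability criterion for greedy quantization; see [6].

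**Lemma 5.** Let $\mathcal A$ be an arithmetic progression from $\alpha$ to $\alpha'$ with step $2\Delta$. Let $s\ge0$ and $y:\mathbb Z\to[\alpha+s,\alpha'-s]$. If $h$ is monic and $\Delta(\|h\|_1-2)\le s$, then
$$y-q=h*u$$
for some $q:\mathbb Z\to\mathcal A$ and some $u$ with $\|u\|_\infty\le\Delta$.

*Proof.* Start at time $n_0$, with $u_n=0$ for $n<n_0$. Inductively,
$$v_n=y_n-\sum_{k\ge1}h_ku_{n-k}\in[\alpha-\Delta,\alpha'+\Delta].$$
Let $q_n$ be a nearest point of $\mathcal A$ to $v_n$, and put $u_n=v_n-q_n$. Then $|u_n|\le\Delta$, and the identity holds for $n\ge n_0$. Take a pointwise subsequential limit as $n_0\to-\infty$. ∎

For $\mathcal A_M$ and amplitude $\mu$, the condition reads $\|h\|_1\le2+D$.

## 3. The Wold filter of a deep spectral notch

Fix $0<\varepsilon<1$. Choose a smooth even probability density $\chi$, supported in $(-1,1)$, with $\chi\ge1-\varepsilon$ near $[-\frac12,\frac12]$. For $0<w<\frac14$, put $\nu(\xi)=w^{-1}\chi(\xi/w)$.

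For $K>0$ we prescribe the spectral density $e^{2K(1-\nu)}$. Its logarithm has mean zero, and its other cepstral coefficients are $-2K\hat\chi(nw)$. Its Wold filter, and the limit of that filter as $w\to0$, are

$$F(z)=F_{K,w}(z)=\exp\Big(-2K\sum_{n\ge1}\hat\chi(nw)z^n\Big),\qquad S(z)=\exp\Big(-\frac{2Kz}{1-z}\Big).$$

The filter $F$ is monic. Below, the constants $A$ and $A_j$ may depend on $\chi$, but not on $K$ or $w$.

**Lemma 6.**

(i) On the circle, $|F|=e^{K(1-\nu)}$ and
$$|\partial_\xi^jF|\le A_j(1+K)^j\max(w,|\xi|)^{-2j}\,|F|.$$

(ii) Put $L=A(1+K)w^{-2}e^K$. Then $\|F\|_1\le L$. For bounded $u$ on $\mathbb Z^d$, with convolution in the first coordinate,
$$N_w(F*u)\le L\,e^{-(1-\varepsilon)K/w}\|u\|_\infty.$$

(iii) Fix $K$ and integers $k\ge2j+1$. As $w\to0$, we have $(1-z)^kF\to(1-z)^kS$ in $C^j$. Moreover,
$$\|(1-z)^kS\|_{C^j}\le C_k(1+K)^je^K,$$
where $C_k$ depends only on $k$.

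*Proof.* (i) Write $F=e^{K(1-G)}$, where $G=1+2\sum_{n\ge1}\hat\chi(nw)z^n$. On the circle, $\operatorname{Re}G=\nu$.

The series gives $|\partial^j_\xi G|\le A_jw^{-j-1}$. For $|\xi|\ge2w$, the Herglotz formula gives
$$G=i\int\cot\pi(\xi-s)\,\nu(s)\,ds,\tag{2}$$
so $|\partial_\xi^jG|\le A_j|\xi|^{-j-1}$ there. The quotient $\partial_\xi^jF/F$ is a sum of products of at most $j$ derivatives of $KG$, of total order $j$. This proves (i).

(ii) The bound on $\|F\|_1$ follows from (1) and (i).

Choose a smooth real even $\chi_1$, equal to $1$ on $[-\frac12,\frac12]$ and supported where $\chi\ge1-\varepsilon$. Let $\kappa$ have Fourier series $\chi_1(\xi/w)$. Then $F*u-\kappa*F*u$ is $w$-high-pass. By (1) and (i), $\|\kappa*F\|_1\le Le^{-(1-\varepsilon)K/w}$ if $A$ is large enough.

(iii) By (2), $G\to i\cot\pi\xi=(1+z)/(1-z)$ with all derivatives, locally uniformly away from $\xi=0$. By (i) and Leibniz's rule, the derivatives of $(1-z)^kF$ of order at most $j$ are $O(|\xi|)$, uniformly in $w$. These two facts give convergence in $C^j$. The last bound follows from the computation in (i), applied to $i\cot\pi\xi$. ∎

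## 4. From one dimension to all dimensions

A quantizer on $\mathbb Z^{d-1}$ has exponentially small in-band error. We can therefore feed that error into later slices through a filter of exponentially large norm. By Lemma 6, this multiplies the exponent by nearly $1/w$.

**Proposition 7.** If $\rho$ is attainable for $(1,M,\mu')$, then it is attainable for $(d,M,\mu)$ for every $d$ and every $\mu<\mu'$.

*Proof.* Using intermediate amplitudes, it suffices to pass from $(d-1,M,\mu')$ to $(d,M,\mu)$ for $d\ge2$. Fix $0<\rho_2<\rho_1<\rho$, and put
$$\delta=\exp(-\rho_1/w^{d-1}),\qquad K=\rho_2/w^{d-1},\qquad F=F_{K,w}.$$
With $L$ as in Lemma 6(ii), $L\delta\to0$ as $w\to0$. So we may assume $L\delta\le\mu'-\mu$.

Let $y_n$, for $n\in\mathbb Z$, be the slices of $y$ with first coordinate $n$. We construct slices $g_n$ with $\|g_n\|_\infty\le\delta$, starting from $g_n=0$ for $n<n_0$. The slice
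$$v_n=y_n-\sum_{k\ge1}F_kg_{n-k}$$
is bounded by $\mu+L\delta\le\mu'$. By hypothesis we can write
$$v_n-q_n=g_n+e_n,$$
where $q_n$ is $\mathcal A_M$-valued, $\|g_n\|_\infty\le\delta$, and $e_n$ is $w$-high-pass on $\mathbb Z^{d-1}$.

All these slices are uniformly bounded. A pointwise subsequential limit as $n_0\to-\infty$ gives $y-q=F*g+e$ on $\mathbb Z^d$.

The array $e$ is $w$-high-pass. Indeed, each slice of a test array $\kappa$ on $\mathbb Z^d$ is a test array on $\mathbb Z^{d-1}$, and so annihilates each slice of $e$. Lemma 6(ii) now gives
$$N_w(y-q)\le L\delta\,\exp\big(-(1-\varepsilon)\rho_2/w^d\big).$$
Let $\varepsilon\downarrow0$ and $\rho_2\uparrow\rho$. ∎

It remains to construct one-dimensional quantizers.

## 5. Greedy schemes

### Proof of the lower bound in Theorem 2(b)

Let $K\ge1$ and $h=(1-z)^3F$. By Lemma 6(iii) and (1), $h$ converges in $\ell^1$ to $g=(1-z)^3S$ as $w\to0$. By Cauchy–Schwarz and Lemma 6(iii),
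$$\|g\|_1^2\le\sum_n\Big(1+\frac{n^2}{K^2}\Big)^{-1}\cdot\sum_n\Big(1+\frac{n^2}{K^2}\Big)|g_n|^2\le CKe^{2K}.$$

Take $K=\ln D-\frac12\ln\ln D-C'$, with $C'$ a large absolute constant. Then $\|h\|_1\le D$ for small $w$. Lemma 5 gives $y-q=F*((1-z)^3*u)$ with $\|u\|_\infty\le1$.

Since $\varepsilon$ is arbitrary, Lemma 6(ii) shows that $K$ is attainable for $(1,M,\mu)$. For general $d$, apply this at amplitude $(1+\mu)/2$, which halves $D$, and use Proposition 7 and Lemma 4. ∎

### Proof of Theorem 3

We start from Güntürk's filter supported on the points $1+\sigma j^2$ [6]. As I recall, its infinite version and the link with a theta function appear in [7]. The new step is to divide out the factor $S$ and replace it by $F$.

Put $\alpha=\pi/\sqrt\sigma$ and
$$T(z)=1-\frac{\sinh\alpha}{\alpha}\sum_{j\in\mathbb Z}\frac{(-1)^j}{1+\sigma j^2}\,z^{1+\sigma j^2}.$$
The partial fraction expansions
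$$\sum_{j\in\mathbb Z}\frac{(-1)^j}{1+\sigma j^2}=\frac\alpha{\sinh\alpha},\qquad\sum_{j\in\mathbb Z}\frac1{1+\sigma j^2}=\alpha\coth\alpha$$
give $T(1)=0$ and $\|T\|_1=1+\cosh\alpha<2+D$. Fix $0<K<\pi^2/(8\sigma)$.

**Step 1: $T/S$ is bounded in the unit disc.** The derivative $dT/dz$ is a constant multiple of $\sum_j(-1)^jz^{\sigma j^2}$. At $z=e^{-s}$, Poisson summation gives
$$\sum_j(-1)^je^{-\sigma sj^2}=\sqrt{\frac\pi{\sigma s}}\sum_{k\in\mathbb Z}e^{-\pi^2(k+1/2)^2/(\sigma s)}=O(e^{-2K/s})\qquad(s\downarrow0).$$
Since $T(1)=0$, integration gives $T(e^{-s})=O(e^{-2K/s})$.

In the variable $u=(1+z)/(1-z)$ we have $T/S=Te^{K(u-1)}$. This function is continuous on $\operatorname{Re}u\ge0$, of exponential type there, and bounded on the imaginary axis. It is also bounded on the positive axis, because $z=e^{-s}$ corresponds to $u=2/s+O(s)$. The Phragmén–Lindelöf principle, applied in the two quadrants, proves the claim.

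**Step 2: add zeros at $1$.** Let $B=(1-z)/(1-\beta z)$ with $0<\beta<1$. Then $\|B\|_1=2$ and $\|(B-1)(1-z)\|_1=2(1-\beta)$.

Since $T(1)=0$, $T$ is an $\ell^1$ limit of polynomial multiples of $1-z$. Hence $TB\to T$ in $\ell^1$ as $\beta\uparrow1$, and so $TB^6\to T$. Fix $\beta$ with $\|TB^6\|_1<2+D$.

**Step 3: replace $S$ by $F$.** Put
$$P=T\,(1-\beta z)^{-6}\,\frac{(1-z)^3}{S},\qquad h=P\,(1-z)^3F.$$
On the circle, $(1-z)^3/S=e^{-2K}(1-z)^3\overline S$ is of class $C^1$. So $P$ has summable Fourier coefficients. By Step 1, $P$ is bounded and analytic in the disc, and $P(0)=1$. Thus $P$ and $h$ are monic.

By Lemma 6(iii) and (1), $h\to TB^6$ in $\ell^1$ as $w\to0$. So Lemma 5 applies for small $w$. It gives $y-q=F*\tilde u$, with $\tilde u$ bounded independently of $w$ and $y$. By Lemma 6(ii), $K$ is attainable.

Let $K\uparrow\pi^2/(8\sigma)$. The hypothesis on $\mu$ is a strict inequality, so Proposition 7 covers all $d$. The numerical statement is the case $\sigma=6$, where $\cosh(\pi/\sqrt6)<1.942$. ∎

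### The limit of the stability criterion

**Proposition 8.** Let $\rho>0$. Suppose that, along a sequence $w\to0$, there are monic filters $h^{(w)}$ with $\|h^{(w)}\|_1\le1+\gamma$ and $|h^{(w)}|\le e^{-\rho/w}$ for $|\xi|\le w/2$. Then $\cosh\sqrt{8\rho}\le\gamma$.

*Proof.* Let $h$ be a coefficientwise subsequential limit. Then $h$ is monic and $\sum_{n\ge1}|h_n|\le\gamma$. The Poisson inequality for $\ln|h^{(w)}|$ gives, in the limit,
$$|h(x)|\le(1+\gamma)\exp\Big(-\rho\,\frac{1+x}{1-x}\Big),\qquad0<x<1.$$
Put
$$\Phi(t)=t^{-1/2}\Big(\cosh2\sqrt t+\sum_{n\ge1}h_n\cos2\sqrt{(n-1)t}\Big).$$
Its Laplace transform is $\sqrt{\pi/u}\,e^{1/u}h(e^{-1/u})$, which is $O(e^{-2\rho u})$ as $u\to+\infty$.

Therefore $\int_0^{2\rho}\Phi(t)e^{u(2\rho-t)}dt$ is an entire function of exponential type, bounded on the positive axis and on $\operatorname{Re}u\le0$. By Phragmén–Lindelöf and Liouville it is constant. It tends to $0$ as $u\to-\infty$, so $\Phi=0$ on $(0,2\rho]$. Evaluating at $t=2\rho$ gives the claim. ∎

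Equality holds for $\gamma=\cosh(\pi/\sqrt\sigma)$ and $\rho=\pi^2/(8\sigma)$, the values approached in the proof of Theorem 3.

For one bit, $\gamma=1+2p$. The rate $\rho/\ln2$ of such filters is therefore always below $0.313$, and at most $p/(2\ln2)$.

## 6. One bit at large amplitude

To gain the missing factor $\log(1/p)$, we store information in the positions of isolated pulses. We first let the pulses sit at real positions. We then round them one at a time, moving later pulses to compensate. This requires a version of the Wold filter on irregular nodes.

**Lemma 9.** There is an absolute constant $C_0$ with the following property. Fix $K\ge1$ and $0<\varepsilon<1$. Let $W$ be sufficiently small, and put $N=\lceil e^{\varepsilon/W}\rceil$. Let $\mathcal X$ be the set of $(t_0,\dots,t_N)$ with
$$t_j=j+\tau_j,\qquad\tau_0=0,\qquad|\tau_j-\tau_l|\le\tfrac12\ \text{ for all }j,l.$$
Then there are continuous real functions $a_0=1,a_1,\dots,a_N$ on $\mathcal X$ such that
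$$|a_j|\le C_0K^8e^Kj^{-2}\qquad(j\ge1)\tag{3}$$
and
$$\Big|\sum_{j=0}^Na_je^{2\pi i\xi t_j}\Big|\le\eta:=\exp\Big(-\frac{(1-\varepsilon)K-7\varepsilon}W\Big)\qquad(|\xi|\le W/2).\tag{4}$$

*Proof.* Let $h=(1-z)^{17}F_{K,W}$. Then $\sum_nn^ih_n=0$ for $0\le i\le6$. For small $W$, Lemma 6(iii) and (1) give $\sum_n n^7|h_n|\le CK^8e^K$.

Suppose first that $\tau_1,\dots,\tau_N$ are nonzero. Define
$$R(x)=\prod_{l=1}^N\frac{x-l}{x-t_l}=1+\sum_{j=1}^N\frac{c_j}{x-t_j},\qquad\mathcal C(x)=\sum_{n\ge0}\frac{h_n}{x-n},\qquad a_j=\frac{c_j\,\mathcal C(t_j)}{R(0)}.$$

*Proof of (3).* Computing the residues gives
$$\frac{c_j}{R(0)}=\tau_j\,\frac{t_j}j\prod_{\substack{1\le l\le N\\ l\ne j}}\Big(1+\frac{t_j\tau_l}{l(t_j-t_l)}\Big).$$
We have $|t_j-t_l|\ge|j-l|/2$ and $j/2\le t_j\le3j/2$. Also
$$\sum_{l\ge1,\ l\ne j}\frac j{l|j-l|}\le3(1+\ln j).$$
So the product is at most $(ej)^{9/2}$ in modulus, and $|c_j/R(0)|\le C|\tau_j|j^5$.

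The vanishing moments give $\mathcal C(x)=x^{-7}\sum_n n^7h_n/(x-n)$. Since $|\tau_j|=\operatorname{dist}(t_j,\mathbb Z)$, it follows that
$$|\tau_j\mathcal C(t_j)|\le CK^8e^Kj^{-7}.$$
This proves (3). The product $\tau_j\mathcal C(t_j)$ extends continuously to $\tau_j=0$. Hence $a_j$ extends continuously to $\mathcal X$, and it suffices to prove (4) for nonzero $\tau_j$.

*Proof of (4).* Let $\theta(t)=e^{2\pi i\xi t}$, and write $\langle h,\theta\rangle=\sum_n h_n\theta(n)$. Put
$$\theta_x(t)=\frac{\theta(t)-\theta(x)}{t-x}=2\pi i\int_0^\xi e^{2\pi i(ut+(\xi-u)x)}\,du.$$
Expand $\sum_nh_nR(n)\theta(n)$ by partial fractions, and use $R(1)=\dots=R(N)=0$. This gives
$$R(0)\sum_{j=0}^Na_j\theta(t_j)=\langle h,\theta\rangle+\sum_{j=1}^Nc_j\langle h,\theta_{t_j}\rangle-\sum_{n>N}h_nR(n)\theta(n).$$
By Lemma 6(i), each pairing on the right is at most $Ce^{K-(1-\varepsilon)K/W}$ in modulus.

Next, $|1/R(0)|=\prod_l(1+\tau_l/l)\le CN$. For $n>N$,
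$$\Big|\frac{R(n)}{R(0)}\Big|=\prod_{l=1}^N\Big|1+\frac{n\tau_l}{l(n-t_l)}\Big|\le\exp\sum_{l=1}^{n-1}\frac n{l(n-l)}\le Cn^2.$$
The left side of (4) is therefore at most
$$CN^6e^{K-(1-\varepsilon)K/W}+C\sum_{n>N}n^2|h_n|.$$
By (1) and Lemma 6(i), the last sum is $O(N^{-k}W^{-2k-6})$ for each fixed $k$. Take $k>K/\varepsilon$. Then (4) holds for small $W$. ∎

**Proposition 10.** There are absolute constants $m_0$ and $C_1$ such that the following holds. If $m\ge m_0$ is odd and $mp>1$, then $K/m$ is attainable for $(1,2,\mu)$, where
$$K=\ln m-8\ln\ln m-C_1.$$

*Proof.* Choose the constants so that $m\ge100$, $K\ge1$ and $\Gamma:=C_0K^8e^K\le m/20$.

After an affine change, $y$ takes values in $[p,1-p]$ and the alphabet is $\{0,1\}$. We identify a sequence $e$ with the measure $\sum e_n\delta_n$ on $\mathbb R$. Implied constants below may depend on $m,p,\varepsilon$, but not on $y$ or $w$.

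Take real Schwartz functions $\psi$ and $\omega$ such that:

- $\hat\psi$ is supported in $(-\frac12,\frac12)$ and equals $1$ for $|\xi|\le\frac{1-\varepsilon}2$;
- $\hat\omega=1$ on $[-\frac12,\frac12]$.

Write $\psi_w(t)=w\psi(wt)$, and define $\omega_w$ likewise. Then $\psi_w*\omega_w=\psi_w$. By Poisson summation,
$$N_{(1-\varepsilon)w}(e)\le\|\psi_w*e\|_\infty\tag{5}$$
for every bounded sequence $e$.

**Step 1: a binary pattern with one movable pulse per cell.** Cell $j$ is the interval $I_j=[jm-\frac m2,jm+\frac m2]$. Put
$$\bar y_j=\sum_ny_n\Big(1-\frac{|n-jm|}m\Big)_+\in[mp,\,m-mp].$$
Choose an integer $k\ge1/(mp-1)$. The filter $1-(1+\frac1k)z+\frac1kz^{k+1}$ of [6] has norm $2+\frac2k$ and is divisible by $(1-z)^2$. By Lemma 5, there are integers $n_j\in[1,m-1]$ such that $(\bar y_j-n_j)$ is the second difference of a sequence of size $O(1)$.

Define $q^0$ by placing $n_j$ ones in $I_j$, symmetrically about $jm$, as follows. Consider the symbol that is in the minority in this cell.

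- If its count is odd, put one copy at $jm$, and set $x_j^0=jm$.
- If its count is even, put copies at $jm\pm\lfloor m/8\rfloor$, and set $x_j^0=jm+\lfloor m/8\rfloor$.
- Put the remaining copies in two equal blocks at the ends of the cell. These lie at distance more than $m/4$ from $jm$.

Every other integer within $m/10$ of $x_j^0$ carries the majority symbol. Let $s_j=1$ if the minority symbol is $1$, and $s_j=-1$ otherwise. For real positions $x=(x_j)$, put
$$q^x=q^0+\sum_js_j(\delta_{x_j}-\delta_{x_j^0}),\qquad e^x=y-q^x.$$
If all $x_j$ are integers with $|x_j-x_j^0|\le m/10$, then $q^x$ is a binary sequence.

Now split
$$y-q^0=\Big(y-\sum_j\bar y_j\delta_{jm}\Big)+\sum_j(\bar y_j-n_j)\delta_{jm}+\Big(\sum_jn_j\delta_{jm}-q^0\Big).$$
Each of the three terms is a sum over $j$ of measures that have total variation $O(1)$, are supported within $2m$ of $jm$, and have zero mass and zero first moment. For the first term this holds because linear interpolation preserves affine functions. For the second it is the second-difference property, and for the third it is symmetry.

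Integrating twice gives $y-q^0=U''$ with $\|U\|_\infty=O(1)$.

**Step 2: remove the in-band error using real positions.** We maintain an identity
$$\psi_w*e^x=\psi_w'*V.$$
It holds initially with $x=x^0$ and $V=\omega_w'*U$, and then $\|V\|_\infty=O(w)$.

Move each $x_j$ by $d_j=-s_j\int_{I_j}V$. This adds to $e^x$ the derivative of $\sum_js_j\mathbf 1_{[x_j,x_j+d_j]}$. Here the indicator is oriented, so that its integral is $d_j$. The function
$$Z=V+\sum_js_j\mathbf 1_{[x_j,x_j+d_j]}$$
has integral zero on each cell, and $L^1$ norm at most $2m\|V\|_\infty$ there.

The identity now holds with $V$ replaced by $\omega_w*Z$, and
$$\|\omega_w*Z\|_\infty\le2m\|\omega_w'\|_1\|V\|_\infty\le\tfrac12\|V\|_\infty$$
for small $w$.

Iterate this step. The total displacement of each pulse is $O(w)$, so all the intervals stay in their cells. In the limit, for small $w$,
$$\psi_w*e^x=0,\qquad|x_j-x_j^0|\le1.$$

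**Step 3: round the positions.** Apply Lemma 9 with $W=mw$. We round the pulses $i=i_0,i_0+1,\dots$ in turn.

To round pulse $i$, move it to a nearest integer in unit time, at constant velocity $v$ with $|v|\le\frac12$. Move the next $N$ pulses simultaneously by
$$\dot x_{i+j}=s_is_{i+j}\,v\,a_j(t_0,\dots,t_N),\qquad t_l=\frac{x_{i+l}-x_i}m.$$
The right side is defined and continuous while $|x_l-x_l^0|\le m/8$ for all $l$, because then $|x_l-lm|\le m/4$.

By (3), the total displacement of any pulse from its position in $x^0$, over all steps, is at most
$$1+\tfrac12+\tfrac\Gamma2\sum_{j\ge1}j^{-2}\le\frac m{10}.$$
So Peano's theorem gives a solution for the whole unit of time. Pulses that have already been rounded never move again.

While pulse $i$ is being rounded, $(\psi_w*e^x)(t)$ changes at the rate
$$s_iv\sum_{j=0}^Na_j\,\psi_w'(t-x_{i+j}).$$
By Fourier inversion and (4), this is $O(\eta)$. If $|t-im|>2m(N+1)$, it is also $O(w^{-l}|t-im|^{-l})$ for each fixed $l$, by (3) and the decay of $\psi$.

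Sum over $i$, taking $l>2+K/\varepsilon$. For small $w$,
$$\|\psi_w*e^x\|_\infty=O\big(N\eta+w^{-l}N^{1-l}\big)\le\exp\Big(-\frac{(1-\varepsilon)K-9\varepsilon}{mw}\Big).$$

This bound is uniform in $i_0$. Let $i_0\to-\infty$ along a subsequence on which every position converges. The limiting positions are integers, so $q^x$ is binary. The bound passes to the limit by dominated convergence. Finally, apply (5) and let $\varepsilon\downarrow0$. ∎

**Proof of Theorem 2(a).** Let $m$ be the least odd integer greater than $1/p$, so that $m\le1/p+2$. The inequality $mp>1$ persists when $\mu$ is increased slightly. By Propositions 10 and 7, $K/m$ is attainable in every dimension. For small $p$,
$$K/m\ge p\big(\ln\tfrac1p-8\ln\ln\tfrac1p-C\big).$$
Lemma 4 gives the stated bound. The limit follows from $H(p)=p\log_2\frac1p+O(p)$ and the upper bound proved below. ∎

## 7. The entropy bounds and the proof of Theorem 1

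For completeness, we extend the counting argument of [11] to all dimensions.

Fix a kernel $\varphi$, a number $b>1$, and $0<\delta<\mu/4$. Choose a real Schwartz function $g$ with spectrum in $Q$, such that $g(0)=1$ and $g(bk)=0$ for $k\in\mathbb Z^d\setminus\{0\}$. A product of sinc functions with a narrow-band Schwartz function will do. Choose $\gamma>0$ with $\gamma\sum_k|g(t-bk)|\le\delta$ for all $t$.

Let $\lambda$ be large, and suppose that $E(\lambda)<\eta<\delta$. Consider the functions
$$f_v(t)=\mu-\delta+\sum_{k\in\{1,\dots,n\}^d}v_k\,g(t-bk),\qquad v_k\in4\eta\mathbb Z\cap[0,\gamma].$$
There are at least $(\gamma/4\eta)^{n^d}$ of them. They belong to $\mathcal B_\mu$ and satisfy $f_v\ge\mu-2\delta$. For each $v$, choose an array $q^v$ with error less than $\eta$.

Choose $\ell$, independent of $n$, so that the samples outside
$$J=\mathbb Z^d\cap\lambda[-\ell,bn+\ell]^d$$
contribute less than $\eta$ to any reconstruction on $[0,bn]^d$. If $q^v=q^{v'}$ on $J$, then evaluation at $bk$ gives $|v_k-v'_k|<4\eta$ for all $k$, so $v=v'$.

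The restrictions $q^v|_J$ are thus distinct, and there are at most $M^{|J|}$ of them. Letting $n\to\infty$ gives
$$\log_2(\gamma/4\eta)\le(b\lambda)^d\log_2M.$$

Now let $M=2$. On the sampling grid the reconstruction is $\kappa*q^v$, where $\kappa\in\ell^1$ has sum $1$. Its values are at least $\mu-3\delta$. For large $n$, the average of $q^v$ over $J$ is therefore at least $\mu-4\delta$, uniformly in $v$.

So at most a fraction $p+2\delta<\frac12$ of the entries of $q^v|_J$ equal $-1$. There are at most $2^{|J|H(p+2\delta)}$ such arrays, and hence
$$\log_2(\gamma/4\eta)\le(b\lambda)^dH(p+2\delta).$$

These inequalities hold for every $\eta$ between $E(\lambda)$ and $\delta$, and $\gamma$ does not depend on $\lambda$. Let $\lambda\to\infty$, then $\delta\downarrow0$ and $b\downarrow1$. We obtain
$$r_d(M,\mu)\le\log_2M,\qquad r_d(2,\mu)\le H(p).$$
This completes the proof of Theorem 2.

It remains to prove the lower bound in Theorem 1. By Theorem 2(a), $r_d(2,\mu)\ge H(p)/2$ whenever $p$ is below some absolute constant $p_1>0$. For $p\ge p_1$, apply Theorem 3 with a fixed $\sigma$ satisfying $\cosh(\pi/\sqrt\sigma)<1+2p_1$, and use $H(p)\le1$. ∎

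## References

1. A. R. Calderbank and I. Daubechies, *The pros and cons of democracy*, IEEE Trans. Inform. Theory 48 (2002).
2. I. Daubechies and R. DeVore, *Approximating a bandlimited function using very coarsely quantized data: a family of stable sigma-delta modulators of arbitrary order*, Ann. of Math. 158 (2003).
3. P. Deift, C. S. Güntürk and F. Krahmer, *An optimal family of exponentially accurate one-bit Sigma-Delta quantization schemes*, Comm. Pure Appl. Math. 64 (2011); arXiv:1001.5079.
4. M. Derpich, E. Silva, D. Quevedo and G. Goodwin, *On optimal perfect reconstruction feedback quantizers*, IEEE Trans. Signal Process. 56 (2008).
5. M. Gerzon and P. Craven, *Optimal noise shaping and dither of digital signals*, 87th AES Convention (1989).
6. C. S. Güntürk, *One-bit sigma-delta quantization with exponential accuracy*, Comm. Pure Appl. Math. 56 (2003).
7. C. S. Güntürk, *Approximation by power series with ±1 coefficients*, Int. Math. Res. Not. (2005).
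8. R. Joy, F. Krahmer and A. Lupoli, *On trajectory-based stability analysis for 1-bit Sigma-Delta quantization and its application to the second-order case*, arXiv:2605.17127.
9. F. Krahmer and A. Lupoli, *Towards digital halftoning on closed manifolds*, arXiv:2609.17276.
10. F. Krahmer and A. Veselovska, *Enhanced digital halftoning via weighted Sigma-Delta modulation*, arXiv:2202.04986.
11. F. Krahmer and R. Ward, *Lower bounds for the error decay incurred by coarse quantization schemes*, Appl. Comput. Harmon. Anal. 32 (2012); arXiv:1004.3517.
12. J. Krampe, J.-P. Kreiss and E. Paparoditis, *Estimated Wold representation and spectral density-driven bootstrap for time series*, arXiv:1712.07371.
13. O. Ordentlich and U. Erez, *Performance analysis and optimal filter design for Sigma-Delta modulation via duality with DPCM*, arXiv:1501.01829.
14. M. Pourahmadi, *Exact factorization of the spectral density and its application to forecasting and time series analysis*, Comm. Statist. Theory Methods 12 (1983).
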